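\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theo}{Theorem}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Le}[Theo]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sd}{\mathrm{sd}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title{The asymmetric Ashkin--Teller model: switching, surface tension
and two phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Ashkin--Teller model on the square lattice with three
different couplings. We prove the conjecture of Wu and Lin (1974) that it
has two phase transitions as soon as its largest coupling is unique. More
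precisely, away from three symmetric lines, the self-dual surface lies in
the interior of a phase where exactly one of the three spins is ordered.
The proof treats two different Ising models as one eight-vertex model,
switches the parameters of two copies of a row, and starts from the
free-fermion point, where the model factorizes. We also show that at the
first transition, order cannot coexist with a finite susceptibility.
\end{abstract}

\tableofcontents

\section{Introduction}

The Ashkin--Teller model, or AT-model, was introduced in 1943 \cite{AT}.
Following Fan \cite{Fan}, it is usually presented as two Ising models
$\sigma^1,\sigma^2$ on the same graph with a four-spin interaction. With
$\sigma^3=\sigma^1\sigma^2$, its energy is
\[
H=-\sum_{xy}\left(J_1\sigma^1_x\sigma^1_y+J_2\sigma^2_x\sigma^2_y
+J_3\sigma^3_x\sigma^3_y\right).
\]
The three spins play the same role, so we may order the couplings as
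$J_1\geq J_2\geq J_3$. On the square lattice the model has a self-dual
surface. Wegner \cite{Wegner} noticed that, unlike for the Ising model,
self-duality does not locate the transition in general. Wu and Lin
\cite{WuLin} then conjectured that there are \emph{two} transitions, which
merge only when $J_1=J_2$; see also \cite[Chapter 12]{Baxter}.

Several cases are known. Pfister \cite{Pfister} obtained two transitions
when one coupling is sufficiently dominant. Giuliani and Mastropietro
\cite{GM} treated small four-spin interactions by renormalization. Building
on Glazman and Peled \cite{GP}, Aoun, Dober and Glazman \cite{ADG} settled
the ferromagnetic model when two couplings are equal: there is one
transition if $J_1=J_2\geq J_3$, and there are two if $J_1>J_2=J_3$. They
use the fact that the self-dual model is then a six-vertex model, itself
coupled to FK-percolation. (For recent exact results on that six-vertex
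model, see \cite{FK26}.) With three different couplings this structure is
lost, and to our knowledge the conjecture has remained open. We prove it
here.

It is convenient to use weights. An edge has weight $w_0$ if all three
spins agree across it, and weight $w_i$ if only $\sigma^i$ does. At inverse
temperature $\beta$,
\[
w_0=e^{\beta(J_1+J_2+J_3)},\qquad w_i=e^{\beta(2J_i-J_1-J_2-J_3)}.
\]
The self-dual surface is $w_0=w_1+w_2+w_3$. Our main result has no
assumption on the signs of the couplings.

\begin{Theo}\label{theo:main}
Let $w^\circ\in(0,\infty)^4$ be self-dual, with
$w^\circ_1>\max(w^\circ_2,w^\circ_3)$. There are a neighbourhood $U$ of
$w^\circ$ in $(0,\infty)^4$ and constants $C,\gamma>0$ such that, for every
$w\in U$, every ergodic translation-invariant Gibbs measure satisfies
\[
\langle\sigma^1_x\rangle\neq0,\qquad
\langle\sigma^i_x\rangle=0,\qquad
|\langle\sigma^i_x\sigma^i_y\rangle|\leq Ce^{-\gamma|x-y|}
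\qquad(i=2,3).
\]
\end{Theo}

If $J_1>J_2\geq J_3$ and $J_2+J_3>0$, the model is self-dual at a unique
inverse temperature $\beta_\sd$. By standard arguments no spin is ordered
for small $\beta$, and all three can be ordered for large $\beta$.
Theorem~\ref{theo:main} therefore gives at least two transitions. For
non-negative couplings we can say more. Let
$m_i(\beta)=\langle\sigma^i_x\rangle^+_\beta$ be the magnetizations in the
plus state, and let $\beta_i=\inf\{\beta: m_i(\beta)>0\}$.

\begin{Cor}\label{cor:wulin}
If $J_1>J_2\geq J_3\geq0$ and $J_2>0$, then
\[
0<\beta_1<\beta_\sd<\beta_2=\beta_3<\infty .
\]
\end{Cor}

Together with \cite{ADG}, this shows that the ferromagnetic model has two
ordering transitions exactly when $J_1>J_2$. Separating the transitions
also lets us study the first of them, at which the model is not known to be
integrable.

\begin{Theo}\label{theo:chi}
Under the hypotheses of Corollary~\ref{cor:wulin}, if $m_1(\beta)>0$ then
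$\sum_x\langle\sigma^1_0\sigma^1_x\rangle^{\mathrm{free}}_\beta=\infty$.
\end{Theo}

In particular, at $\beta_1$ an ordered state cannot coexist with a free
state having exponential decay, as happens for Potts models with $q>4$. We
do not prove that $m_1(\beta_1)=0$.

Our setting is related to Melotti's work \cite{Melotti} on the free-fermion
eight-vertex model, or 8V-model. There, two independent Ising models with
\emph{different} couplings are encoded in a single 8V-model. That model is
then studied in two copies, whose parameters can be switched after a Fourier
transform on $\Z_2^2$, and a well-chosen pair of parameters degenerates into
something simpler. We use a similar encoding for two interacting Ising models.

First, a spin-vertex correspondence going back to Wegner \cite{Wegner}
bounds the weight of long connections in the AT-model by a twisted 8V
partition function.

Second, we take two copies of a row. The switching identity of
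\cite{Melotti} is specific to free fermions, but the Yang--Baxter equation
still exchanges the parameters of the two rows, by an operator that is
diagonal in the Fourier basis. At a degenerate pair of parameters, this
shows that the transfer matrix is almost unitary on the boundary of a strip
(Theorem~\ref{theo:inv}). The number of zeros of an eigenvalue in the strip
is then invariant under deformation. We compute it at the free-fermion point,
using the factorization into two Ising models, and deduce that the surface
tension is positive. Theorem~\ref{theo:inv} is a quantitative form of the
inversion relation of Stroganov \cite{Stroganov} and Baxter, and the
degeneration is the fusion of Kulish, Reshetikhin and Sklyanin \cite{KRS}.
Baxter computed the free energy and the tension in
\cite{Baxter72,Baxter73}, under assumptions on the location of zeros. We
prove the two inequalities that we need.

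Third, we have to leave the self-dual surface, and to exclude that other
phases coexist on it. We do both with chessboard estimates \cite{FILS},
which we transfer to all translation-invariant Gibbs measures in the spirit
of Biskup and Koteck\'y \cite{BK}.

\subsection*{Outline of the paper}

Section~\ref{sec:def} introduces the models and their bond variables.
Section~\ref{sec:sv} contains the spin-vertex correspondence.
Section~\ref{sec:tm} deals with transfer matrices and ends with the bound
on the surface tension, Corollary~\ref{cor:tension}. In
Section~\ref{sec:gibbs} we prove the three results above. Computations with
elliptic functions are gathered in Appendix~\ref{sec:app}.

\section{Definitions}\label{sec:def}

Colour $(i,j)\in\Z^2$ black if $i+j$ is even, and white otherwise. Each
face $f$ of $\Z^2$ has a black diagonal and a white diagonal. The black
diagonals form a square lattice, which carries the AT-model, and the white
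diagonals form its dual. Translations are always colour-preserving.

\subsection{Ashkin--Teller model}

Write $\sigma^i_f$ for the product of $\sigma^i$ over the two black vertices
of $f$. The weight of $f$ is $W(\sigma^1_f,\sigma^2_f)$, where
\[
W(+,+)=w_0,\quad W(+,-)=w_1,\quad W(-,+)=w_2,\quad W(-,-)=w_3.
\]
For even $N,M$, let $\ZZ_{N,M}$ be the partition function on the torus of
width $N$ and height $M$. The pressure
$p(w)=\lim\frac1{NM}\log\ZZ_{N,M}$, with $N,M\to\infty$, exists and is
continuous in $w$.

A function has \emph{boundary condition}
$\epsilon=(\epsilon_h,\epsilon_v)\in\{\pm\}^2$ if the translations by
$(N,0)$ and $(0,M)$ multiply it by $\epsilon_h$ and $\epsilon_v$
respectively.

\subsection{Bond variables}

Exchanging $\sigma^2$ and $\sigma^3$ if necessary, we assume from now on
that
\begin{equation}\label{eq:order}
w_0>w_1>w_2\geq w_3>0.
\end{equation}
Given $\sigma^1$, the spin $\sigma^2$ is a ferromagnetic Ising model, and we
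let $\omega^2$ be its FK representation. That is, given the spins, each
black diagonal with $\sigma^2_f=+$ is independently open with probability
$1-W(\sigma^1_f,-)/W(\sigma^1_f,+)$, and all others are closed. The joint
weight then depends on $\sigma^2$ only through the constraint that
$\sigma^2$ is constant on the clusters of $\omega^2$. We define $\omega^1$
in the same way, with the two spins exchanged.

A \emph{$2$-path} is a path of open diagonals of $\omega^2$. A
\emph{$1$-path} is a path of white diagonals, each crossing a closed
diagonal of $\omega^1$. Theorem~\ref{theo:main} will follow from the fact
that both kinds of paths are short. On the torus, let $\mathcal W_i$ be the
event that some closed $i$-path winds once vertically and has zero
horizontal winding. Its unnormalized weight is $\ZZ_{N,M}(\mathcal W_i)$.

\subsection{Eight-vertex model}

An 8V-configuration assigns a sign $\xi$ to each edge of $\Z^2$, with
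product $+1$ around each face. Let $V=\C^2$, let $\sX,\sY,\sZ$ be the Pauli
matrices, and let $P$ be the flip of $V\otimes V$. The weight of a face is
an entry of
\[
\mathbf R=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix},
\]
where the first factor of $V\otimes V$ records the left and right edges, and
the second records the bottom and top edges. Put
$e=|{+}{+}\rangle+|{-}{-}\rangle$. The \emph{Fourier basis} of $V\otimes V$
is
\[
e,\qquad(\sZ\otimes1)e,\qquad(\sX\otimes1)e,\qquad(\sY\otimes1)e.
\]
In this basis $P\mathbf R$ is diagonal, with entries $a+d$, $a-d$, $c+b$,
$c-b$.

Let $0<k<1$, let $K,K'$ be the associated complete elliptic integrals, and
let $s(u)=-i\operatorname{sn}(iu|k)$. For $0<\lambda<K'$, let $\mathbf R(u)$
have the weights
\begin{equation}\label{eq:param}
a=1,\qquad b=k\,s(u)s(\lambda-u),\qquad
c=\frac{s(\lambda-u)}{s(\lambda)},\qquad d=\frac{s(u)}{s(\lambda)}.
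\end{equation}
These are Baxter's weights \cite[Section 10.4]{Baxter} with $(a,b)$ and
$(c,d)$ exchanged, and they are positive for $0<u<\lambda$. Set
\[
\delta=\min(\lambda,K'-\lambda),\qquad
\theta=\tanh\frac{\pi K}{2\delta}<1 .
\]
The next two lemmas are classical; see Appendix~\ref{sec:app}.

\begin{Le}\label{le:param}
Let $b,c>0$ and $a>b+2c$. Then $(a,b,c,c)$ is proportional to
\eqref{eq:param} at $u=\lambda/2$, for some $k$ and $\lambda$. If $b/a\to0$
while $c/a$ converges in $(0,\frac12)$, then $\theta$ converges in $(0,1)$.
\end{Le}

\begin{Le}\label{le:R}
There is a scalar function $\kappa$, positive on $[0,\lambda]$, such that
$\kappa$, $1/\kappa$ and $R=\mathbf R/\kappa$ are holomorphic on
$-\delta<\re u<\lambda+\delta$ and continuous in $\lambda$, and such that
the following hold.
\begin{enumerate}
\item $R(0)=P$, $R(\lambda)=|e\rangle\langle e|$, $R(u)^*=R(\bar u)$ and
$R(u)R(-u)=1$.
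\item Both partial transposes of $R(u)$ are equal to $R(\lambda-u)$.
\item $R(u+2iK)=(\sZ\otimes1)R(u)(\sZ\otimes1)$.
\item $(P\mathbf R(u-v))_{12}\,R_{13}(u)R_{23}(v)
=R_{13}(v)R_{23}(u)\,(P\mathbf R(u-v))_{12}$.
\item For $|\re u|<\delta$, the matrix $R(u)$ with parameter $K'-\lambda$ is
a non-zero multiple of $(1\otimes\sY)R(-u)(\sY\otimes1)$, taken with
parameter $\lambda$.
\end{enumerate}
\end{Le}

For $g\in\{1,\sX\}$, the transfer matrix on $V^{\otimes N}$ is
\[
t_g(u)=\tr_0\left[g_0\,R_{0N}(u)\cdots R_{01}(u)\right].
\]
The choice $g=\sX$ makes $\xi$ horizontally antiperiodic. The matrix $R$
commutes with $g\otimes g$, so by Lemma~\ref{le:R}(4) the matrices $t_g(u)$
commute for fixed $g$. By (1)--(3),
\begin{equation}\label{eq:sym}
t_g(u)^*=t_g(\lambda-\bar u),\qquad t_1(u+2iK)=t_1(u),\qquad
t_\sX(u+2iK)=-t_\sX(u).
\end{equation}
Each family is thus normal, and has an orthonormal eigenbasis that does not
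depend on $u$.

\section{Spin-vertex correspondence}\label{sec:sv}

To AT weights we associate
\begin{equation}\label{eq:abcd}
a=w_0+w_1,\qquad b=w_2-w_3,\qquad c=w_0-w_1,\qquad d=w_2+w_3 .
\end{equation}
Then $a-b-c-d=2(w_1-w_2)>0$, and self-duality means $c=d$. Let
$\ZZ^{8V}(\epsilon)$ be the 8V partition function on the $N\times M$ torus
with these weights and boundary condition $\epsilon$.

\begin{Prop}\label{prop:sv}
Let $w$ be self-dual. There is $C=C(w)$ such that, for $i=1,2$,
\begin{align}
2^{-NM/2}\ZZ^{8V}(+,+)&\leq e^{C(N+M)}\ZZ_{N,M},\label{eq:sv1}\\
\ZZ_{N,M}(\mathcal W_i)&\leq
2\cdot2^{-NM/2}\left(\ZZ^{8V}(-,+)+\ZZ^{8V}(-,-)\right).\label{eq:sv2}
\end{align}
\end{Prop}

\begin{proof}
Let $\mu$ be a spin configuration on the white vertices, and let $\mu_f$ be
its product over the white diagonal of $f$. Give $f$ the weight $a$, $c$,
$d$ or $b$ when $(\sigma^1_f,\mu_f)$ is respectively $(+,+)$, $(+,-)$,
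$(-,+)$ or $(-,-)$. Let $2\Sigma(\epsilon,\epsilon')$ be the total weight
of the pairs $(\sigma^1,\mu)$ with boundary conditions $\epsilon$ and
$\epsilon'$.

On an edge joining a black vertex $x$ to a white vertex $y$, set
$\xi=\sigma^1_x\mu_y$. This map is two-to-one onto 8V-configurations, and it
preserves weights because $c=d$. Hence
\begin{equation}\label{eq:sectors}
\ZZ^{8V}(\epsilon'')=\sum_{\epsilon\epsilon'=\epsilon''}
\Sigma(\epsilon,\epsilon').
\end{equation}

Next, write $W(+,\sigma^2_f)=\frac12(a+c\sigma^2_f)$ and
$W(-,\sigma^2_f)=\frac12(d+b\sigma^2_f)$, expand the product over faces, and
sum over $\sigma^2$. The terms that survive are even subgraphs of the black
lattice, and these are the domain walls of a configuration $\mu$. Such a
subgraph has odd vertical winding exactly when $\epsilon'_h=-$. Let
$\ZZ^\pm(\epsilon)$ be the AT partition function with boundary condition
$\epsilon$ for $\sigma^1$ and $(+,\pm)$ for $\sigma^2$. We obtain
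\begin{equation}\label{eq:expand}
\ZZ^\pm(\epsilon)=2^{-NM/2}\Big(\sum_{\epsilon'_h=+}\Sigma(\epsilon,\epsilon')
\pm\sum_{\epsilon'_h=-}\Sigma(\epsilon,\epsilon')\Big).
\end{equation}
Changing $\epsilon$ modifies the weights of $O(N+M)$ faces only, so
\eqref{eq:sv1} follows.

By the FK representation, $\ZZ^-(+,+)$ is the weight of the event that
$\omega^2$ has no cycle of odd vertical winding. Therefore
$\ZZ_{N,M}(\mathcal W_2)\leq\ZZ^+(+,+)-\ZZ^-(+,+)$. Similarly, on
$\mathcal W_1$ no cycle of $\omega^1$ winds horizontally, so
\[
\ZZ_{N,M}(\mathcal W_1)\leq\ZZ^+(-,+)\leq\ZZ^+(-,+)+\ZZ^-(-,+).
\]
By \eqref{eq:expand}, both bounds only involve terms with
$\epsilon_h\epsilon'_h=-$. Then \eqref{eq:sectors} gives \eqref{eq:sv2}.
\end{proof}

\section{Transfer matrices}\label{sec:tm}

\subsection{Switching two rows}

\begin{Theo}\label{theo:inv}
For $g\in\{1,\sX\}$, $N\geq1$ and $u\in i\R$,
\[
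\|t_g(u)^*t_g(u)-1\|\leq3\theta^N .
\]
\end{Theo}

\begin{proof}
Let $0,0'$ be the auxiliary spaces of two rows. For $|\re u|<\delta$ set
$\LL_j(u)=R_{0j}(u+\lambda)R_{0'j}(u)$, so that
\[
t_g(u+\lambda)t_g(u)=\tr_{00'}\left[(g\otimes g)\,\LL_N(u)\cdots\LL_1(u)\right].
\]
For every matrix $A$ we have
$\langle e|(A\otimes1)=\langle e|(1\otimes A^T)$. By Lemma~\ref{le:R}(1,2),
this gives $\langle e|_{00'}\LL_j=\langle e|_{00'}$. So $\LL_j$ preserves
$e^\perp\otimes V$, and we call its restriction $\mathcal L_j$. The matrix
$g\otimes g$ is diagonal in the Fourier basis and fixes $e$. Hence
\[
t_g(u+\lambda)t_g(u)=1+E(u),\qquad
E(u)=\tr_{e^\perp}\left[(g\otimes g)\,\mathcal L_N(u)\cdots\mathcal L_1(u)\right].
\]
By \eqref{eq:sym}, $E$ is $2iK$-periodic and $E(u)^*=E(-\bar u)$, and our
goal is to bound $E$ on $i\R$. Since
\[
\LL_j(0)=|e\rangle\langle e|_{0j}\,P_{0'j}=P_{0'j}\,|e\rangle\langle e|_{00'},
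\]
we have $\mathcal L_j(0)=0$. Thus $E$ vanishes to order at least $N$ at $0$.

We claim that for $\lambda\neq K'/2$ there is a matrix $G\geq0$, diagonal in
the Fourier basis and with kernel $\C e$, such that
\begin{equation}\label{eq:G}
\LL_j(u)\,G\,\LL_j(u)^*=G
\end{equation}
on one of the two lines $\re u=\pm\delta/2$.

Suppose first that $\lambda<K'/2$, so that $\delta=\lambda$. Take
$G=P\mathbf R(-\lambda)$. Its eigenvalues are
\[
0,\qquad2,\qquad\frac{s(2\lambda)}{s(\lambda)}\left(1\mp k\,s(\lambda)^2\right),
\]
and the last three are positive because $k\,s(K'/2)^2=1$. By
Lemma~\ref{le:R}(4), $G$ switches the parameters of the two rows:
\[
G\,R_{0j}(u)R_{0'j}(u+\lambda)=\LL_j(u)\,G .
\]
If $\re u=-\lambda/2$, then $\bar u=-\lambda-u$, and
\[
\LL_j(u)^*=R_{0'j}(-\lambda-u)R_{0j}(-u)
=\left(R_{0j}(u)R_{0'j}(u+\lambda)\right)^{-1}.
\]
This proves \eqref{eq:G}.

Suppose now that $\lambda>K'/2$. We can write
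$\LL_j(u)=(R_{0j}(u)^{-1})^{T_0}R_{0'j}(u)$, where $T_0$ is the partial
transpose, and this expression does not depend on the normalization of $R$.
By Lemma~\ref{le:R}(5), $\LL_j(u)$ is equal to
$\LL_j(-u)(-\sY\otimes\sY)_{00'}$ taken with parameter $K'-\lambda$. The
last factor is unitary and diagonal in the Fourier basis. So \eqref{eq:G}
holds on $\re u=\delta/2$, with the matrix $G$ of parameter $K'-\lambda$.

On the line where \eqref{eq:G} holds, each $G^{-1/2}\mathcal L_jG^{1/2}$ is
unitary. Then $E(u)$ is the partial trace of a unitary over a space of
dimension $3$, so $\|E(u)\|\leq3$. The same bound holds on the opposite
line, because $E(u)^*=E(-\bar u)$.

On the strip $|\re u|\leq\delta/2$, the function $\tan(\pi u/2\delta)$ has a
single simple zero. Its modulus is $1$ on the boundary and tends to $1$ at
infinity. The maximum principle for bounded functions in a strip gives
\[
\|E(u)\|\leq3\,|\tan(\pi u/2\delta)|^N .
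\]
For $u=iy$ we may take $|y|\leq K$ by periodicity, and the right-hand side
is then at most $3\theta^N$. The case $\lambda=K'/2$ follows by continuity.
\end{proof}

Let $\tau(u)$ be a joint eigenvalue of $t_g$. By Theorem~\ref{theo:inv} and
\eqref{eq:sym},
\begin{equation}\label{eq:bdry}
\big||\tau(u)|^2-1\big|\leq3\theta^N\qquad\text{when }\re u\in\{0,\lambda\}.
\end{equation}
The size of $\tau(\lambda/2)$ is therefore governed by the zeros of $\tau$
between these two lines.

\begin{Prop}\label{prop:twist}
$\|t_\sX(\lambda/2)\|\leq\theta\,(1+3\theta^N)^{1/2}$.
\end{Prop}

\begin{proof}
By \eqref{eq:sym}, every eigenvalue $\tau$ of $t_\sX$ is real and
$2iK$-antiperiodic on the line $\re u=\lambda/2$. It thus vanishes at some
$u_*=\lambda/2+iy_*$ with $|y_*|\leq K$. Apply the maximum principle to
$\tau(u)/\tan(\pi(u-u_*)/2\lambda)$ on $0\leq\re u\leq\lambda$. With
\eqref{eq:bdry} we get
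\[
|\tau(\lambda/2)|\leq(1+3\theta^N)^{1/2}\tanh(\pi K/2\lambda),
\]
and $\lambda\geq\delta$.
\end{proof}

\subsection{Starting from the free-fermion point}

The value $\lambda=K'/2$ corresponds to $ab=cd$, which in terms of
\eqref{eq:abcd} is $J_3=0$. These weights are dual to the free-fermion ones,
and the model splits into two Ising models
\cite[Section 3]{Melotti}. We use the following form of Onsager's solution
\cite[Section 7.9]{Baxter}. Consider the Ising model on the diagonal square
lattice, with an even number $n$ of spins per periodic row and couplings
$K_1,K_2>0$. Put $h^{-1}=\sinh2K_1\sinh2K_2$. The largest eigenvalue of its
two-row transfer matrix is
\begin{equation}\label{eq:onsager}
\prod_{j=1}^n2\left(\cosh2K_1\cosh2K_2+\eta_j\sinh2K_1\sinh2K_2\right),
\qquad\eta_j=\Big(1+h^2-2h\cos\tfrac{(2j-1)\pi}{n}\Big)^{1/2}.
\end{equation}

\begin{Prop}\label{prop:top}
If $4$ divides $N$ and $3\theta^N<1$, then $t_1(\lambda/2)$ has an
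eigenvalue at least $(1-3\theta^N)^{1/2}$.
\end{Prop}

\begin{proof}
The matrices $t_1(u)$ preserve the subspace $\sZ^{\otimes N}=1$, and for
$0<u<\lambda$ their entries on it are positive. They therefore share a
Perron vector. Let $\tau_0(u)$ be its eigenvalue, which is holomorphic in
$u$ and continuous in $\lambda$. We show that $\tau_0$ has no zero in
$0\leq\re u\leq\lambda$. The maximum principle for $1/\tau_0$ and
\eqref{eq:bdry} then finish the proof.

Keep $k$ fixed and move $\lambda$ to $K'/2$. This decreases $\theta$, so by
\eqref{eq:bdry} no zero ever lies on the boundary of the strip. By the
argument principle, the number of zeros per period does not change. We may
thus assume $\lambda=K'/2$.

Then $b=cd$ in \eqref{eq:param}. Write $\xi$ as the product of the two spins
at the ends of each edge, as in Section~\ref{sec:sv}. The weight of a face
is then the product of a factor $c$ if the spins on its north-west diagonal
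disagree, and a factor $d$ if those on its north-east diagonal disagree. The
black and the white spins are two Ising models with $e^{-2K_1}=c$ and
$e^{-2K_2}=d$, and the condition $\sZ^{\otimes N}=1$ says that both are
horizontally periodic. Applying \eqref{eq:onsager} with $n=N/2$ gives, for
$0<u<\lambda$,
\begin{equation}\label{eq:ff}
\kappa(u)^N\tau_0(u)=\prod_{j=1}^{N/2}\tfrac12
\left((1+c^2)(1+d^2)+\eta_j(1-c^2)(1-d^2)\right).
\end{equation}
By \eqref{eq:s}, $d=\sqrt k\,s(u)$ and $c^{\pm1}=\sqrt k\,s(\lambda\mp u)$.
The addition formula \eqref{eq:add} then gives
\[
h^{-1}=\frac{(1-c^2)(1-d^2)}{4cd}=\frac{s'(\lambda)}2 .
\]
So the positive numbers $\eta_j$ do not depend on $u$, and \eqref{eq:ff}
extends analytically to the strip.

By \eqref{eq:s}, $k|s(u)|^2=1$ on the lines $\re u=\pm K'/2$. By the maximum
principle, $|c|<1$ and $|d|<1$ for $0<\re u<\lambda$. Thus
$\frac{1+c^2}{1-c^2}$ and $\frac{1+d^2}{1-d^2}$ have positive real parts, so
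their product is not $-\eta_j$. No factor in \eqref{eq:ff} vanishes.
\end{proof}

\subsection{Surface tension}

\begin{Cor}\label{cor:tension}
Let $w$ be self-dual and satisfy \eqref{eq:order}. There is $\theta<1$ such
that, for all even $N,M$ and $i=1,2$,
\[
\ZZ_{N,M}(\mathcal W_i)\leq
2^{N+2}\,e^{p(w)NM}\,\theta^M(1+3\theta^N)^{M/2}.
\]
\end{Cor}

\begin{proof}
Suppose that $w_2>w_3$. Apply Lemma~\ref{le:param} to the weights
\eqref{eq:abcd}, and put $\Lambda=a\,\kappa(\lambda/2)/\sqrt2$. Then
\[
2^{-NM/2}\ZZ^{8V}(\epsilon)
=\Lambda^{NM}\tr\left[t_g(\lambda/2)^M\,(g')^{\otimes N}\right],
\]
where $g$ is $1$ or $\sX$ according to whether $\epsilon_h$ is $+$ or $-$,
and $g'$ is defined likewise from $\epsilon_v$.

Take $\epsilon=(+,+)$ and let $M=N\to\infty$ along multiples of $4$. As
$t_1(\lambda/2)$ is self-adjoint, Proposition~\ref{prop:top} bounds the
trace from below by $(1-3\theta^N)^{N/2}$, which tends to $1$. By
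\eqref{eq:sv1}, $\Lambda\leq e^{p(w)}$.

For $\epsilon_h=-$ the trace is at most $2^N\|t_\sX(\lambda/2)\|^M$. We
conclude with \eqref{eq:sv2} and Proposition~\ref{prop:twist}.

The case $w_2=w_3$ follows by taking a limit along the self-dual surface,
using the second part of Lemma~\ref{le:param}.
\end{proof}

\section{Gibbs measures}\label{sec:gibbs}

\subsection{Chessboard estimates}

Fix an even $L$ and $i\in\{1,2\}$. Tile the plane by \emph{blocks} of width
$3L$ and height $L$, with corners in $L\Z^2$. A block is \emph{crossed} if
some $i$-path inside it joins its bottom side to its top side. This event is
the union of at most $9L^2$ events $\mathcal A_{x,y}$, in which the
endpoints $x,y$ of the path are prescribed.

Consider a torus of $2m\times2n$ blocks. Given the spins on two opposite
lines of the tiling, the two halves of the torus are independent mirror
images of each other. The measure is therefore reflection positive. Let
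$\ZZ^{m,n}(\mathcal A)$ be the weight of the event that in every block the
reflected copy of $\mathcal A$ occurs. The chessboard estimate \cite{FILS}
states that, if $\mathcal A_1,\dots,\mathcal A_r$ are reflected to distinct
blocks, then the probability that they all occur is at most
\[
\prod_{j=1}^r\left(\ZZ^{m,n}(\mathcal A_j)/\ZZ_{6Lm,2Ln}\right)^{1/4mn}.
\]
Define
\[
\varepsilon_L(w)=\max_{i=1,2}\ \sum_{x,y}
\ZZ^{1,L}(\mathcal A_{x,y})^{1/4L}\,e^{-3L^2p(w)} .
\]
This quantity involves one finite torus and the pressure, so it is
continuous in $w$.

\begin{Le}\label{le:chess}
Let $w$ satisfy \eqref{eq:order}, and let $\PP$ be a translation-invariant
Gibbs measure, equipped with its bond variables. For every finite set $F$ of
blocks,
\[
\PP(\text{all blocks of $F$ are crossed})\leq\varepsilon_L(w)^{|F|}.
\]
\end{Le}

\begin{proof}
We have $\ZZ^{m,n}(\mathcal A)=\tr(SS^T)^n$, where $S$ is the matrix of
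weights of one row of blocks, indexed by its bottom and top spins. The same
holds for columns. Using $\tr B^m\leq(\tr B)^m$ for $B\geq0$ in both
directions, we get
\[
\ZZ^{m,mL}(\mathcal A)\leq\ZZ^{1,L}(\mathcal A)^{m^2}.
\]
Now sum the chessboard estimate over the endpoints. On the torus of
$2m\times2mL$ blocks, any $r$ given blocks are all crossed with probability
at most $\varepsilon_{L,m}^{\,r}$, where
$\varepsilon_{L,m}\to\varepsilon_L(w)$ as $m\to\infty$.

Place disjoint translates $F_1,\dots,F_\ell$ of $F$ in this torus, with
$\ell$ of order $m^2$. Let $I_j$ be the indicator that all blocks of $F_j$
are crossed. For $z>0$, expanding the product gives
\[
\mathbb E_{\mathrm{torus}}\prod_j(1+zI_j)
\leq\big(1+z\,\varepsilon_{L,m}^{|F|}\big)^{\ell}.
\]
All weights are positive, so by the DLR equations the expectation under
$\PP$ is larger by a factor at most $e^{O(m)}$. On the other hand, let
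$\rho$ be the probability in the statement. By Jensen's inequality and
translation invariance, the expectation under $\PP$ is at least
$(1+z)^{\ell\rho}$. Letting $m\to\infty$ yields
\[
\rho\log(1+z)\leq\log\big(1+z\,\varepsilon_L(w)^{|F|}\big).
\]
It remains to divide by $z$ and let $z\to0$.
\end{proof}

\subsection{The intermediate phase}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We may assume $w^\circ_2\geq w^\circ_3$ and consider only weights that
satisfy \eqref{eq:order}. If $w^\circ_2=w^\circ_3$, the other half of the
neighbourhood is obtained by exchanging $\sigma^2$ and $\sigma^3$.

In the event defining $\ZZ^{1,L}(\mathcal A_{x,y})$, the paths in a column
of blocks meet at the reflected copies of $x$ and $y$. They form a closed
path, so $\mathcal W_i$ occurs. Corollary~\ref{cor:tension} with $N=6L$ and
$M=2L^2$ gives
\[
\varepsilon_L(w^\circ)\leq36L^2\,\theta^{L/2}(1+3\theta^{6L})^{L/4}
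\xrightarrow[L\to\infty]{}0 .
\]
Fix $L$, and then a neighbourhood $U$ of $w^\circ$, such that
$\varepsilon_L<64^{-12}$ on $U$. Let $w\in U$, and let $\PP$ be an ergodic
translation-invariant Gibbs measure.

The $3L\times L$ and $L\times3L$ rectangles with corners in $L\Z^2$ split
into six tilings. By symmetry Lemma~\ref{le:chess} applies to each of them,
with crossings in the short direction. An $i$-path that reaches distance
$r>3L$ from its starting point visits a self-avoiding sequence of
$n=\lfloor r/L\rfloor$ squares of side $L$, consecutive ones sharing at
least a corner. Each of these squares is surrounded by four rectangles, one
of which the path crosses. A rectangle arises in this way from at most two
squares. So at least $n/12$ of the crossed rectangles are distinct and lie
in the same tiling. Counting the choices of squares and rectangles,
\begin{equation}\label{eq:decay}
\PP(\text{an $i$-path from $x$ reaches distance $r$})
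\leq4\cdot32^n\,\varepsilon_L^{n/12}\leq4\cdot2^{-n}.
\end{equation}

For $i=2$, all clusters of $\omega^2$ are thus finite. Flipping $\sigma^2$
on one of them, with $\sigma^1$ fixed, preserves the measure and flips
$\sigma^3$ as well. Hence, for $j=2,3$, we have
$\langle\sigma^j_x\rangle=0$, and $|\langle\sigma^j_x\sigma^j_y\rangle|$ is
at most the probability that $\omega^2$ connects $x$ to $y$. By
\eqref{eq:decay} this decays exponentially.

For $i=1$, \eqref{eq:decay} and the Borel--Cantelli lemma show that there is
no infinite $1$-path, and that only finitely many $1$-circuits surround a
given point. By planarity, $\omega^1$ has exactly one infinite cluster. The
bonds are obtained from the spins and independent i.i.d.\ variables, so
their joint law is ergodic. The value of $\sigma^1$ on the infinite cluster
is therefore deterministic. Finite clusters can be flipped, so
\[
|\langle\sigma^1_x\rangle|=\PP(x\text{ is in the infinite cluster})>0.
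\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wulin}]
By Griffiths' inequalities, the plus state exists and is translation
invariant and extremal, hence ergodic, and each $m_i$ is non-decreasing.
Theorem~\ref{theo:main} gives $m_1>0=m_2=m_3$ on an open interval containing
$\beta_\sd$. So $\beta_1<\beta_\sd<\min(\beta_2,\beta_3)$.

Griffiths' inequalities also give $m_2\geq m_1m_3$ and $m_3\geq m_1m_2$,
whence $\beta_2=\beta_3$. Finally, $\beta_1>0$ by high-temperature
uniqueness, and $\beta_2<\infty$ by comparison with the Ising model of
coupling $J_2$.
\end{proof}

\subsection{Lee--Yang property and the first transition}

Away from the self-dual surface, \eqref{eq:abcd} defines a checkerboard
8V-model, which is not known to be integrable. It still satisfies
$a>b+c+d$, which is the condition of the Lee--Yang theorem of Suzuki and
Fisher \cite{SF}.

We use the joint random-cluster representation of Pfister and Velenik
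\cite{PV}. For non-negative couplings, the numbers
\[
q_{00}=w_3,\quad q_{10}=w_1-w_3,\quad q_{01}=w_2-w_3,\quad
q_{11}=w_0-w_1-w_2+w_3
\]
are non-negative. On a finite graph, the pair $(\omega^1,\omega^2)$ has
weight $\prod_fq_{\omega^1_f\omega^2_f}$, times a factor $2$ for each
cluster of $\omega^1$ and each cluster of $\omega^2$. Colouring the clusters
independently produces $(\sigma^1,\sigma^2)$. The wired measures converge to
a translation-invariant measure $\phi^+$. Under $\phi^+$, $m_1$ is the
probability that a vertex lies in an infinite cluster of $\omega^1$, and the
probability that $\omega^2$ connects $x$ to $y$ is at most
$\langle\sigma^2_x\sigma^2_y\rangle^+$.

\begin{proof}[Proof of Theorem~\ref{theo:chi}]
Let $\chi$ be the sum in the statement, and suppose that $m_1(\beta)>0$ and
$\chi<\infty$. As $m_1(\beta_\sd)>0$ and $\chi$ is non-decreasing in
$\beta$, we may assume $\beta\leq\beta_\sd$.

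Let $\phi_n$ be the free measure on an $n\times n$ box of the black lattice.
Colour independently the clusters of $\omega^1$ and the dual clusters of
$\omega^2$, the outer face being one dual vertex. This gives spins
$\sigma^1$ and $\mu$. By Euler's formula, colouring the dual clusters
instead of the primal ones replaces $q_{01},q_{11}$ by
$\frac12q_{01},\frac12q_{11}$. Summing over the bonds, we find that
$(\sigma^1,\mu)$ has the weights $a,c,d,b$ of Section~\ref{sec:sv}. Let $S$
be the sum of $\xi=\sigma^1_x\mu_y$ over all \emph{corners} $(x,y)$, that is,
pairs of a vertex and an adjacent face of the box.

\emph{Upper bound.} Give each edge of the box the following polynomial in
variables attached to its four corners:
\[
Q=a(1+z_1z_2z_3z_4)+b(z_1z_3+z_2z_4)+c(z_1z_2+z_3z_4)+d(z_1z_4+z_2z_3).
\]
Write $Q=A+z_4\tilde A$, where $A=a+bz_1z_3+cz_1z_2+dz_2z_3$. The polynomial
$A$ has no zero in the closed unit polydisc, and $|\tilde A|=|A|$ when
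$|z_1|=|z_2|=|z_3|=1$. By the maximum principle, $Q$ has no zero in the open
polydisc.

Asano's lemma \cite{Asano} says that if
$\alpha_0+\alpha_1z+\alpha_2z'+\alpha_3zz'$ has no zero for $|z|,|z'|<1$,
then $\alpha_0+\alpha_3z$ has none for $|z|<1$. Apply it to the product of
the polynomials $Q$, contracting the two copies of each corner. The result
is the generating polynomial of $\xi$. So the even function
$h\mapsto\mathbb E\,e^{hS}$ has only imaginary zeros. As in Newman
\cite{Newman}, Hadamard's factorization gives, for real $h$,
\[
\log\mathbb E\,e^{hS}\leq\tfrac12h^2\,\mathbb E S^2\leq8h^2\chi n^2 .
\]
For the last step, note that the correlation of $\xi$ at two corners is at
most the probability that $\omega^1$ connects their black vertices.

\emph{Lower bound.} By Theorem~\ref{theo:main} and Griffiths' inequalities,
$\langle\sigma^2_x\sigma^2_y\rangle^+_\beta$ decays exponentially. Under
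$\phi^+$, the dual of $\omega^2$ therefore has an infinite cluster almost
surely. So does $\omega^1$, with positive probability. Since $q_{10}>0$, we
can force the state $(1,0)$ on all edges of a large box that meets both
clusters. Hence, with positive probability, a given corner $(x,y)$ has $x$
and $y$ in these two infinite clusters.

It follows that there is $\rho>0$ such that, for all $n$, the following
event has $\phi^+$-probability at least $\rho$: for at least $\rho n^2$
corners $(x,y)$, the vertex $x$ is connected in $\omega^1$ to the boundary
of the box, and $y$ is connected in the dual of $\omega^2$ to the outer
face. Changing boundary conditions modifies the number of clusters by
$O(n)$, so this event has $\phi_n$-probability at least $e^{-O(n)}$.

At a further cost $e^{-O(n)}$, all clusters involved in these connections
are coloured $+$. The conditional mean of $S$ is then at least $\rho n^2$.
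By Jensen's inequality, $\log\mathbb E\,e^{hS}\geq h\rho n^2-O(n)$.

Comparing the two bounds as $n\to\infty$ gives $\rho\leq8h\chi$ for every
$h>0$, which is a contradiction.
\end{proof}

\appendix

\section{Proof of Lemmas~\ref{le:param} and~\ref{le:R}}\label{sec:app}

The function $s$ is odd and increases from $0$ to $\infty$ on $[0,K')$. Its
poles are the points of $K'+2K'\Z+2iK\Z$. The standard formulas for
$\operatorname{sn}$ become
\begin{gather}
s(u+2iK)=-s(u),\qquad k\,s(u)s(K'-u)=1,\qquad
s'^2=(1+s^2)(1+k^2s^2),\label{eq:s}\\
s(v\pm u)=\frac{s(v)s'(u)\pm s(u)s'(v)}{1-k^2s(u)^2s(v)^2},\qquad
s(v+u)s(v-u)=\frac{s(v)^2-s(u)^2}{1-k^2s(u)^2s(v)^2}.\label{eq:add}
\end{gather}

\begin{proof}[Proof of Lemma~\ref{le:param}]
Normalize $a=1$. Since $1-b>2c$, there is $k\in(0,1)$ such that
\[
(1+b/k)(1+bk)=\frac{(1-b^2)^2}{4c^2}.
\]
Since $b<1$, there is $\lambda\in(0,K')$ such that $k\,s(\lambda/2)^2=b$.
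Then \eqref{eq:add} with $u=v=\lambda/2$ gives $s(\lambda/2)/s(\lambda)=c$.

If $b\to0$ and $c\to c_0\in(0,\frac12)$, then $b/k\to(2c_0)^{-2}-1>0$. So
$k\to0$, $K\to\pi/2$, $K'\to\infty$ and $s\to\sinh$. It follows that
$\lambda$ converges in $(0,\infty)$, and $\theta$ in $(0,1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:R}]
The weights \eqref{eq:param} are holomorphic for $\lambda-K'<\re u<K'$. The
eigenvalues of $P\mathbf R(u)$ are
\begin{equation}\label{eq:eig}
a\pm d=1\pm\frac{s(u)}{s(\lambda)},\qquad
c\pm b=\frac{s(\lambda-u)}{s(\lambda)}
\left(1\pm\frac{s(u)}{s(K'-\lambda)}\right).
\end{equation}
By \eqref{eq:add}, $\mathbf R(u)\mathbf R(-u)$ is the scalar
$\varrho(u)=1-s(u)^2/s(\lambda)^2$. This function is even, $2iK$-periodic
and positive on $i\R$, and it has no zero or pole for $|\re u|<\lambda$.
In that strip we can thus write
$\log\varrho(u)=\sum_{n\in\Z}\varrho_ne^{n\pi u/K}$, with real coefficients
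$\varrho_n=\varrho_{-n}$. Define
\[
\log\kappa(u)=\sum_{n\in\Z}
\frac{\varrho_n\,e^{n\pi u/K}}{1+e^{n\pi\lambda/K}},
\qquad-\lambda<\re u<2\lambda .
\]
Then $\kappa(u)\kappa(-u)=\varrho(u)$, $\kappa(\lambda-u)=\kappa(u)$ and
$\kappa(0)=1$, which gives (1).

A partial transposition exchanges $c$ and $d$, and so does
$u\mapsto\lambda-u$; this is (2). The shift by $2iK$ changes the signs of
$c$ and $d$; this is (3).

Point (4) is Baxter's star-triangle relation \cite[Section 10.4]{Baxter}.
Exchanging $(a,b)$ with $(c,d)$ amounts to conjugating $P\mathbf R$ by
$\sX\otimes1$, or equivalently by $1\otimes\sX$. This preserves the relation
in its braid form, as one sees by conjugating by $\sX$ on the middle factor.

Finally, conjugation by $\sY\otimes1$ exchanges the eigenvalues $a\pm d$ and
$c\mp b$. By \eqref{eq:s} and \eqref{eq:eig}, the matrix $P\mathbf R(u)$
with parameter $K'-\lambda$ is equal to
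\[
\frac{s(\lambda)}{s(\lambda+u)}\,(\sY\otimes1)\,P\mathbf R(-u)\,(\sY\otimes1),
\]
taken with parameter $\lambda$. This is (5).
\end{proof}

\end{document}
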